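\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}

\def\BZ{\mathbb{Z}} \def\BQ{\mathbb{Q}} \def\BF{\mathbb{F}} \def\BT{\mathbb{T}}
\def\fa{\mathfrak{a}} \def\fb{\mathfrak{b}} \def\fc{\mathfrak{c}}
\def\fl{\mathfrak{l}} \def\fL{\mathfrak{L}} \def\fn{\mathfrak{n}}
\def\fp{\mathfrak{p}} \def\fq{\mathfrak{q}} \def\fX{\mathfrak{X}}
\def\CA{\mathcal{A}} \def\CL{\mathcal{L}} \def\CO{\mathcal{O}} \def\CT{\mathcal{T}}
\def\N{\mathrm{N}}
\DeclareMathOperator{\Gal}{Gal} \DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Alt}{Alt} \DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Fitt}{Fitt} \DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\res}{res} \DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section] \newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma} \newtheorem{prop}[thm]{Proposition}
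\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Equidistribution of anticyclotomic Iwasawa modules\\ of Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how the anticyclotomic Iwasawa module of a Hilbert modular form,
taken modulo $p$, is distributed when the level is raised at admissible primes.
It follows the law of the cokernel of a large random alternating matrix over the
Iwasawa algebra. We deduce the exact distribution of $\lambda$-invariants. For
almost all definite levels we also deduce finite generation of Mordell--Weil
groups over the whole anticyclotomic $\BZ_p^d$-extension, with no restriction
on $d$.
\end{abstract}

Key words: Selmer groups, $p$-adic $L$-functions, level raising, anticyclotomic
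extensions, random matrices.

MSC classification code: 11R23, 11F41, 11R45

\section*{Introduction}

Two basic questions of Iwasawa theory are how Mordell--Weil groups grow in a
tower, and how the invariants of the tower change under congruences of modular
forms. For anticyclotomic towers the known answers to both are incomplete.

The Euler system of Bertolini and Darmon \cite{BD05} was extended to Hilbert
modular forms by Longo \cite{Longo}, Wang \cite{Wang} and Xie \cite{Xie}.
Together with the nonvanishing theorems of Cornut and Vatsal \cite{CV} and Hung
\cite{Hun}, it shows that in the definite case the Selmer group over the
anticyclotomic $\BZ_p^d$-extension is cotorsion. This gives finite generation of
Mordell--Weil groups only for $d=1$ \cite[Corollary 0.3]{Xie}. For $d>1$ a
nonzero $p$-adic $L$-function may vanish on a whole $\BZ_p$-line of characters,
and equidistribution of CM points does not exclude this.

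As for congruences, Pollack and Weston \cite[Theorem 7.1]{PW} and Castella, Kim
and Longo \cite{CKL} expressed the change of the $\lambda$-invariant by local
terms when the level changes at split primes. These formulas do not cover inert
primes, which are the ones used in the Euler system. Other statistical questions
about anticyclotomic invariants are studied in \cite{HKR}.

In this paper we show that raising the level at inert primes makes the Iwasawa
module random, with an explicit law. We then use this law to control all
$\BZ_p$-lines at once.

Let $K$ be a CM quadratic extension of a totally real field $F$, and let $\fp$
be a prime of $F$ above $p\geq5$. Let $K_\infty/K$ be the anticyclotomic
$\BZ_p^d$-extension attached to $\fp$, where $d=[F_\fp:\BQ_p]$, and let $\Gamma$
be its Galois group. Fix a Hilbert newform $f$ of even parallel weight $k$,
trivial central character and level $\fn=\fn^+\fn^-$ prime to $p$, ordinary at
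all primes above $p$. The primes dividing $\fn^+$ split in $K$, and $\fn^-$ is a
square-free product of inert primes. Let $T$ be the reduction of the self-dual
Galois representation $V_f$, realized over the field $\BF$ generated by its
traces. Put $q=\#\BF$ and $\Omega=\BF[[\Gamma]]$. We impose the hypothesis (H)
of Section \ref{sec:galois}.

Let $\CA$ be the set of square-free products of admissible primes. Densities in
$\CA$ are natural densities for the ordering by norm. A \emph{level raising at
$\fa\in\CA$} is an ordinary newform $g$ of weight $k$, trivial central character
and level $\fn\fa$, with residual representation $T$. (For their existence,
which we do not use, see \cite{DT,Gee}.) To $\fa$ we attach an $\Omega$-module
$\fX_\fa$. Up to extension of scalars it is the reduction of the dual Selmer
group over $K_\infty$ of every such $g$. Let
$\delta(\fa)=(\delta^+,\delta^-)\in(\BZ/2)^2$ record the parities of the
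dimensions of the two eigenspaces of complex conjugation on the residual Selmer
group over $K$. Let $e(\fa)\in\{0,1\}$ be congruent to $\delta^++\delta^-$. If
$f$ satisfies the assumptions of \cite{Xie}, then $e(\fa)=0$ exactly when the
level $\fn\fa$ is definite.

Let $\iota$ be the involution of $\Omega$ that inverts $\Gamma$, with
eigenspaces $\Omega^\pm$. Consider a Haar random alternating matrix
\begin{equation}\label{eq:model}
\begin{pmatrix}A&B\\-B^{\mathrm t}&C\end{pmatrix},\qquad
A\in M_a(\Omega^+),\quad B\in M_{a\times b}(\Omega^-),\quad C\in M_b(\Omega^+).
\end{equation}
When $a,b\to\infty$ with $(a,b)\equiv\delta \pmod 2$, the law of its cokernel
tends to a probability measure $\nu_\delta$ (Corollary \ref{cor:limit}). The
central result of the paper is as follows.

\begin{thm}\label{thm:main}
Assume $(\mathrm H)$. For each $\delta$ the set
$\CA_\delta=\{\fa:\delta(\fa)=\delta\}$ has density $1/4$, and the modules
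$\fX_\fa$, $\fa\in\CA_\delta$, are equidistributed for $\nu_\delta$. That is,
for every $m\geq0$ and every module $Y$ over $R_m=\BF[\Gamma/\Gamma^{p^m}]$, the
$\fa$ with $\fX_\fa\otimes R_m\cong Y$ have density
$\nu_\delta\{\fX:\fX\otimes R_m\cong Y\}$ in $\CA_\delta$.
\end{thm}

This is a self-dual counterpart of the random matrix heuristic of Ellenberg,
Jain and Venkatesh \cite{EJV}. For $m=0$ each eigenspace follows the
Poonen--Rains distribution \cite{PR,BKLPR}. We give three applications.

\begin{cor}\label{cor-a}
Assume $(\mathrm H)$. For all $\fa$ in a subset of $\CA$ of density one, every
level raising $g$ at $\fa$ has the following properties.
\begin{enumerate}
\item $\dim H^1_f(K,V_g\otimes\chi)\leq e(\fa)$ for all but finitely many
characters $\chi$ of $\Gamma$ of finite order.
\item If $k=2$ and $e(\fa)=0$, then $\mathbf A_g(K_\infty)$ is finitely
generated, where $\mathbf A_g$ is the abelian variety attached to $g$.
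\end{enumerate}
\end{cor}

\begin{cor}\label{cor-b}
Assume $(\mathrm H)$ and $d=1$. Among the $\fa$ with $e(\fa)=0$, those with
$\dim_\BF\fX_\fa=2j$ have a density $\pi_j>0$, given by
\[
\sum_{j\geq0}\pi_jz^j=\frac12\prod_{i\geq0}
\frac{(1-q^{-2i-1})^2\,(1+zq^{-i})}{1-z^2q^{-2i-1}} .
\]
\end{cor}

The third application concerns the $p$-adic $L$-function
$L_p(K_\infty,f)=\theta(f)^2$. We write $(\mathrm{MC})$ for the statement that
its reduction generates the Fitting ideal $\Fitt_0(\fX_1)$, after extension of
scalars. This is the main conjecture for $f$ modulo a uniformizer. It holds
whenever $\theta(f)$ is a unit, by \cite[Theorem 4.1]{Xie}.

\begin{thm}\label{thm:analytic}
Assume $(\mathrm H)$, the assumptions of \cite[Theorem 0.2]{Xie} $($in particular
$\fn$ is definite$)$, and $(\mathrm{MC})$. Let $g$ be a level raising at $\fa$
with $e(\fa)=0$. Then the reduction of $L_p(K_\infty,g)$ generates
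$\Fitt_0(\fX_\fa)$. Consequently:
\begin{enumerate}
\item if $\fa$ is outside a set of density zero, then $L(g/K,\chi,k/2)\neq0$ for
all but finitely many characters $\chi$ of $\Gamma$ of finite order;
\item if $d=1$, the $\lambda$-invariant of $L_p(K_\infty,g)$ is
$\dim_\BF\fX_\fa$, and so equals $2j$ with density $\pi_j$.
\end{enumerate}
\end{thm}

The words ``density one'' cannot be replaced by ``all''. In Section
\ref{sec:example} we exhibit a definite level with $d=2$ at which finite
generation fails. We do not determine the exceptional levels.

\vskip 10pt

The proof of Theorem \ref{thm:main} runs as follows. We attach to each pair of
admissible primes a symbol $a(\fl,\fl')\in\Omega$, and show that $\fX_\fa$ is
presented by a matrix of these symbols. The matrix is alternating. This is a
form of the Second Reciprocity Law, and we obtain it from global duality, in the
manner of \cite[Theorem 3.13]{Xie}. The construction is modelled on the
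organizing matrices of Mazur and Rubin \cite{MR05} and on Howard's study of
bipartite Euler systems \cite{How}.

For fixed $\fl$, the symbol is the value at $\fl'$ of a Hecke character ramified
at $\fl$. A bilinear estimate then shows that the symbols between the large
prime factors of a typical $\fa$ are independent and uniform. The small prime
factors are removed by a Schur complement. This way of treating matrices of
R\'edei type was developed for twist families in \cite{HB,FK,KMR,Smi}. It
reaches the whole Iwasawa algebra here because admissible primes split
completely in $K_\infty/K$.

Corollary \ref{cor-a} comes from a count. A random Pfaffian vanishes to order
$p^m$ along a given line with probability exponentially small in $p^m$, while at
most $p^{md}$ lines can be distinguished to that order.

\section*{Notations}

We write $\epsilon$ for the $p$-adic cyclotomic character, $\N$ for the absolute
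norm, and $\omega(\fa)$ for the number of prime factors of $\fa$. Frobenius
elements are arithmetic.

Let $K_m$ be the fixed field of $\Gamma^{p^m}$. For $0\leq m\leq\infty$ put
$D_m=\Gal(K_m/F)$, and let $R_\infty=\Omega$. Fix $c\in D_\infty\setminus\Gamma$.
Then $c^2=1$, $c\gamma c=\gamma^{-1}$ for $\gamma\in\Gamma$, and all elements of
$D_\infty\setminus\Gamma$ are conjugate. Hence a prime of $F$ that is inert in
$K$ and does not divide $p$ splits completely in $K_\infty/K$.

\section{Automorphic forms and Galois representations}\label{sec:galois}

Let $g$ be $f$ or a level raising at $\fa$. Let $V_g$ be its Galois
representation, twisted to have determinant $\epsilon$. Its coefficient field
$E_g$ has ring of integers $\CO_g$, uniformizer $\varpi$ and residue field
$\BF_g$. Let $A_g$ be the quotient of $V_g$ by a stable lattice. For
$v\mid p\fn^-\fa$ there is a $G_{F_v}$-stable line $F_v^+V_g$ with the following
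properties \cite[\S1.1]{Xie}.
\begin{quote}
$\bullet$ If $v\mid p$, inertia acts on the line by $\epsilon^{k/2}$ and on the
quotient by $\epsilon^{1-k/2}$.\\
$\bullet$ If $v\mid\fn^-\fa$, the line is the space of inertia invariants, and
$G_{K_v}$ acts trivially on the quotient.
\end{quote}

\begin{defn}
A prime $\fl\nmid p\fn$ is \emph{admissible of sign} $s_\fl\in\{\pm1\}$ if it is
inert in $K$, if $\N\fl^2\not\equiv1\pmod p$, and if Frobenius acts on $T$ with
eigenvalues $s_\fl$ and $s_\fl\N\fl$. We let $F^+_\fl T$ be the eigenline for
$s_\fl\N\fl$.
\end{defn}

\noindent{\bf Hypothesis} (H). 1. $T$ is absolutely irreducible on $G_K$, and
there are admissible primes of both signs.

2. For $v\mid p$, the reduction of $\epsilon^{k-1}$ is ramified at $v$, and
$H^0(K_w,T/F_v^+T)=0$ for $w\mid v$.

3. If $v\mid\fn^-$ and $\N v^2\equiv1\pmod p$, then $T$ is ramified at $v$.

4. If $v\mid\fn^+$, then $T$ and $V_f$ have the same conductor at $v$.
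\vskip 5pt

By (H2) and (H3), the reductions $F_v^+T$ of the lines $F_v^+V_g$ are defined
over $\BF$ and do not depend on $g$. If $p$ is unramified in $K$ and $p>k+1$,
then (H2)--(H4) follow from the conditions $(\mathrm{CR}^+)$, $(\mathrm{PO})$ and
$(\fn^+\text{-min})$ of \cite{Xie}. Dihedral $T$ are allowed.

\begin{lem}\label{lem:image}
Let $G$ be the image of $G_K$ in $\mathrm{GL}(T)$. Then $G$ is also the image of
$G_{K_\infty}$, we have $H^1(G,T)=0$, and $G$ spans $\End_\BF(T)$ over $\BF_p$.
\end{lem}
\begin{proof}
By Dickson's classification, either $p\nmid\#G$, or $G$ has a normal subgroup
$\mathrm{SL}_2(\BF')$ of index prime to $p$. The latter is perfect and contains
$-1$. In both cases $G$ has no nontrivial quotient of $p$-power order, and
$H^1(G,T)=0$.

By absolute irreducibility, the $\BF_p$-span of $G$ is a central simple algebra
of degree two over the trace field of $G$. Let $\sigma$ be an automorphism of
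$\BF$ fixing this field. Then $T^\sigma$ is isomorphic to $T$ or to its twist by
the character of $K/F$. The twist is excluded, because the Frobenius of an
admissible prime lies outside $G_K$ and has trace in $\BF_p^\times$. So
$\sigma=1$.
\end{proof}

\section{Selmer groups}\label{sec:selmer}

\subsection{Basic properties and control}

Let $0\leq m\leq\infty$ and $R=R_m$. Let $W=R\oplus cR$ be the (completed) group
algebra of $D_m$ over $\BF$. The group $G_F$ acts on $W$ on the left and $R$ acts
on the right. Right multiplication by $c$ is an $\iota$-semilinear involution
$J$. The rule
\[
[r_1+cr_2,\ r_1'+cr_2']=r_1r_2'+r_2r_1'
\]
defines a perfect symmetric $R$-bilinear pairing on $W$, invariant under $G_F$.
So $\BT_m=T\otimes_\BF W$ carries a perfect alternating pairing with values in
$R(1)$. The resulting local Tate pairings
$\langle\cdot,\cdot\rangle_v$ on $H^1(F_v,\BT_m)$ are symmetric and $R$-valued.

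\begin{defn}
For finite $m$, let $S_\fa(m)$ be the group of classes in $H^1(F,\BT_m)$ that
come from $H^1(F_v,F_v^+T\otimes W)$ at each $v\mid p\fn^-\fa$ and are unramified
at all other finite places. Put $S_\fa(\infty)=\varprojlim S_\fa(m)$.
\end{defn}

Each of these local conditions is stable under $J$ and is its own orthogonal
complement. By Shapiro's lemma $S_\fa(m)$ is the group
$\Sel_{\fn^-\fa}(K_m,T)$ of \cite[Definition 2.1]{Xie}, with $J$ acting as $c$.
We let $\fX_\fa$ be the Pontryagin dual of the direct limit of these groups under
restriction. The parities $\delta^\pm(\fa)$ are those of
$\dim S_\fa(0)^{J=\pm1}$.

For a level raising $g$ at $\fa$, define $\Sel(K_m,A_g)$ in the same way, with
the ordinary condition above $p\fn^-\fa$ and the unramified condition elsewhere.
Let $\fX(g)$ be the dual of the direct limit.

\begin{lem}\label{lem:control}
Let $m$ be finite.
\begin{enumerate}
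\item $\fX_\fa\otimes R_m$ is the dual of $S_\fa(m)$.
\item $\fX(g)/\varpi\cong\fX_\fa\otimes_\BF\BF_g$.
\item The dual of $H^1_f(K_m,V_g)$ is a quotient of $\fX(g)\otimes E_g$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma \ref{lem:image} we have $H^0(K_\infty,T)=0$. By (H2) we have
$H^0(K_{\infty,w},T/F_v^+T)=0$ above $p$, since $\Gamma$ is pro-$p$.

(1) For $m'\geq m$, restriction identifies $H^1(K_m,T)$ with the invariants in
$H^1(K_{m'},T)$. A class satisfies a local condition if and only if its
restriction does. Above $p$ this follows from the vanishing just noted. Away
from $p$ the extension is unramified, and above $\fn^-\fa$ it is split.

(2) We have $H^1(K_m,A_g[\varpi])=H^1(K_m,A_g)[\varpi]$. The local conditions
correspond provided that the local invariants of $A_g/F_v^+A_g$ are divisible
above $p\fn^-\fa$, and the inertia invariants of $A_g$ are divisible elsewhere.
The former invariants are zero above $p$ and are everything above $\fn^-\fa$.
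The latter are divisible by (H4), because reduction preserves Swan conductors.

(3) It suffices to see that $H^1_f(K_m,V_g)$ maps into $\Sel(K_m,A_g)$, as the
kernel of this map is a lattice. Above $p$, the quotient $V_g/F_v^+V_g$ has zero
tangent space and no invariants, so its $H^1_f$ vanishes. Above $\fn^-\fa$,
Frobenius has no fixed vector on $F_v^+V_g$, so the local $H^1_f$ vanishes. At
the other places the classes are unramified.
\end{proof}

\subsection{Cohomology at admissible primes}

For each admissible $\fl$ choose a decomposition group whose Frobenius
$\phi_\fl$ maps to $c\in D_m$. Let $\mathbf e,\mathbf e'\in T$ be eigenvectors
for $s_\fl$ and $s_\fl\N\fl$. On $\BT_m$ the element $\phi_\fl$ has the four
distinct eigenvalues $\pm1$, $\pm\N\fl$. The eigenspaces for $1$ and $\N\fl$ are
free of rank one over $R$, with bases
\[
x=\mathbf e\otimes(1+s_\fl c),\qquad x'=\mathbf e'\otimes(1+s_\fl c).
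\]
The pairing of $x$ with $x'$ is a generator of $\BF(1)$, and $J$ acts on both by
$s_\fl$. The other two eigenspaces have no cohomology. Therefore
\[
H^1(F_\fl,\BT_m)=Ru_\fl\oplus Rw_\fl .
\]
Here $u_\fl\in H^1(F_\fl,\BF x)$ takes the value $x$ at $\phi_\fl$, and
$w_\fl\in H^1(F_\fl,\BF x')$ is normalized by
$\langle u_\fl,w_\fl\rangle_\fl=1$. The two summands are the unramified and the
ordinary condition. The involution $J$ acts on $u_\fl$ and $w_\fl$ by $s_\fl$.

Suppose now that $m$ is finite, and put $L=K_m(T)\supset\mu_p$. Let
$\CT\subset\Gal(L/F)$ be a set of representatives, all mapping to $c$, for the
Frobenius classes of admissible primes. Each $\tau\in\CT$ has a sign $s_\tau$.
We may arrange that $\phi_\fl$ maps to an element $\tau(\fl)\in\CT$, and that
$x$ depends only on $\tau(\fl)$. We do so whenever $\CT$ is used.

Fix $\tau\in\CT$ and let $E\subset L$ be its fixed field. The projection
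$\pi:\BT_m\to\BT_m/(\tau-1)=Rx\cong R$ is $G_E$-invariant. So a class
$z\in H^1(F,\BT_m)$ gives a homomorphism $\psi_{z,\tau}=\pi\circ z:G_E\to R$. If
$\tau(\fl)=\tau$ and $z$ is unramified at $\fl$, then
\begin{equation}\label{eq:frob}
\res_\fl z=\psi_{z,\tau}(\phi_\fl)\,u_\fl .
\end{equation}

\begin{lem}\label{lem:onto}
Suppose $Jz=sz$ with $s=\pm1$. Then $\psi_{z,\tau}$ takes values in the
eigenspace $R^{ss_\tau}$ of $\iota$. Let $H\subset G_L$ be a normal subgroup of
$G_F$ such that $z(H)$ contains $\mathbf t\otimes(1+sc)$ for some nonzero
$\mathbf t\in T$. Then $\psi_{z,\tau}(H)=R^{ss_\tau}$.
\end{lem}
\begin{proof}
We may represent $z$ by a cocycle with values in
$\BT_m^{J=s}=T\otimes R(1+sc)$. Since $\pi\circ J=s_\tau\,\iota\circ\pi$, this
module is mapped by $\pi$ onto $R^{ss_\tau}$. The restriction of $z$ to $G_L$ is
a $G_F$-equivariant homomorphism, so $z(H)$ is an $\BF_p[G_F]$-module. Applying
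$G_{K_m}$ and Lemma \ref{lem:image}, we see that it contains $T\otimes(1+sc)$.
Applying $G_K$, we see that it is all of $\BT_m^{J=s}$.
\end{proof}

The next lemma is the usual rank lowering argument; compare \cite{How,Zha}.

\begin{lem}\label{lem:core}
There is $\fa_0\in\CA$ with $S_{\fa_0}(m)=0$ for all $m$.
\end{lem}
\begin{proof}
Choose $\fa_0$ with $\dim S_{\fa_0}(0)$ minimal. By Lemma \ref{lem:control}(1)
and Nakayama's lemma it is enough to show that this group is zero. Suppose that
it contains $z\neq0$ with $Jz=sz$. We have
$H^1(\Gal(L/F),\BT_0)=H^1(G,T)=0$, so $z(G_L)\neq0$. By Lemma \ref{lem:onto},
$\psi_{z,\tau}(G_L)\neq0$ for $\tau$ of sign $s$. Chebotarev's theorem now gives
an admissible $\fl\nmid\fa_0$ with $\res_\fl z\neq0$.

For $z'\in S_{\fa_0\fl}(0)$, global reciprocity gives
$\langle z,z'\rangle_\fl=0$, hence $\res_\fl z'=0$. Thus $S_{\fa_0\fl}(0)$ is a
subgroup of $S_{\fa_0}(0)$ not containing $z$. This contradicts minimality.
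\end{proof}

\subsection{The matrix of symbols}

Fix $\fa_0$ as in Lemma \ref{lem:core}, and let $0\leq m\leq\infty$. Put
$(u'_\fl,w'_\fl)=(u_\fl,w_\fl)$ if $\fl\nmid\fa_0$, and
$(u'_\fl,w'_\fl)=(w_\fl,u_\fl)$ if $\fl\mid\fa_0$. Thus $Ru'_\fl$ is the local
condition of $S_{\fa_0}(m)$.

For a finite set $I$ of admissible primes, let $S^I$ be obtained from
$S_{\fa_0}(m)$ by dropping the conditions at $I$. The group $S_{\fa_0}(m)$
vanishes and is its own dual Selmer group. So Poitou--Tate duality
\cite[Theorem 2.3.4]{MR04} gives
\begin{equation}\label{eq:PT}
S^I\xrightarrow{\ \sim\ }\bigoplus_{\fl\in I}H^1(F_\fl,\BT_m)/Ru'_\fl .
\end{equation}
(For $m=\infty$ one passes to the limit.) Let $\kappa_\fl\in S^{\{\fl\}}$
correspond to $w'_\fl$. Define $a(\fl,\fl')\in R$ to be the coefficient of
$u'_{\fl'}$ in $\res_{\fl'}\kappa_\fl$, and put
$M_I=(a(\fl,\fl'))_{\fl,\fl'\in I}$. Let $I(\fa)$ be the set of primes dividing
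exactly one of $\fa$ and $\fa_0$.

\begin{prop}\label{prop:matrix}
We have $a(\fl,\fl')=-a(\fl',\fl)\in R^{s_\fl s_{\fl'}}$. Moreover
\[
S_\fa(m)\cong\ker M_{I(\fa)},\qquad \fX_\fa\otimes R_m\cong\coker M_{I(\fa)},
\]
and $\delta^\pm(\fa)$ is the parity of the number of primes of sign $\pm$ in
$I(\fa)$.
\end{prop}
\begin{proof}
The relation $\sum_v\langle\kappa_\fl,\kappa_{\fl'}\rangle_v=0$ reads
$a(\fl,\fl')+a(\fl',\fl)=0$, also when $\fl=\fl'$. By uniqueness
$J\kappa_\fl=s_\fl\kappa_\fl$, so $a(\fl,\fl')\in R^{s_\fl s_{\fl'}}$.

Let $I=I(\fa)$. By (\ref{eq:PT}) the $\kappa_\fl$, $\fl\in I$, form a basis of
$S^I$. An element $\sum r_\fl\kappa_\fl$ lies in $S_\fa(m)$ if and only if
$\sum_\fl r_\fl\,a(\fl,\fl')=0$ for all $\fl'\in I$. This gives the first
isomorphism.

For finite $m$ the second follows by duality and Lemma \ref{lem:control}(1),
since $R_m$ is self-dual. A twist by $\iota$ is harmless, because $\iota(M_I)$
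is conjugate to $M_I$ by the diagonal matrix of signs. The case $m=\infty$
follows by compactness.

Finally, for $m=0$ we have $R^-=0$. Then $M_I$ is the direct sum of two
alternating blocks, one for each sign, and the last assertion follows.
\end{proof}

In particular $e(\fa)\equiv e(1)+\omega(\fa)\pmod 2$, and $e(\fa)$ is the parity
of the $\Omega$-rank of $\fX_\fa$.

Now take $m=\infty$. If $e(\fa)=0$, put $P(\fa)=\Pf M_{I(\fa)}$, which is defined
up to sign. Then $\Fitt_0(\fX_\fa)=(P(\fa)^2)$.

\begin{lem}\label{lem:pfvector}
If $e(\fb)=1$, there is $Z_\fb\in S_\fb(\infty)$ such that for every admissible
$\fl$
\[
\res_\fl Z_\fb=\pm P(\fb/\fl)\,w_\fl\ \text{ if }\fl\mid\fb,\qquad
\res_\fl Z_\fb=\pm P(\fb\fl)\,u_\fl\ \text{ if }\fl\nmid\fb .
\]
If $Z_\fb\neq0$, then $S_\fb(\infty)$ is torsion-free of rank one.
\end{lem}
\begin{proof}
Write $I=I(\fb)=\{\fl_1,\dots,\fl_r\}$ and put
$Z_\fb=\sum_i(-1)^i\Pf(M_{I\setminus\{\fl_i\}})\,\kappa_{\fl_i}$. By the row
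expansion of Pfaffians, the coefficient of $u'_\fl$ in $\res_\fl Z_\fb$ is
$\pm\Pf M_{I\cup\{\fl\}}$ for $\fl\notin I$, and is $0$ for $\fl\in I$. This
proves the formulas. If $Z_\fb\neq0$, then $M_I$ has rank $r-1$.
\end{proof}

\section{Random alternating matrices}\label{sec:random}

Let $R=R_m$ with $m\leq\infty$. Let $I=I^+\sqcup I^-$ be a finite set whose
elements have signs $s_i$. We write $\Alt(I)$ for the group of alternating
matrices $(a_{ij})$ with $a_{ij}\in R^{s_is_j}$, equipped with its Haar
probability measure. For $R=\Omega$ and $(\#I^+,\#I^-)=(a,b)$ this is the model
(\ref{eq:model}). Let $\nu_{a,b}$ be the law of the cokernel, on the
$\sigma$-algebra generated by the functions $\fX\mapsto\fX\otimes R_m$ with $m$
finite. A bar denotes reduction modulo the maximal ideal of $R$, which contains
$R^-$.

\begin{lem}\label{lem:schur}
Let $I=I_0\sqcup I_1$. Fix the rows of $M\in\Alt(I)$ indexed by $I_0$, and let
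$M_{I_1}\in\Alt(I_1)$ be random. Put $N=N^+\oplus N^-=\ker\bar M_{I_0}$. Suppose
that the map $N\to\BF^{I_1}$ given by $\bar M$ is injective. Then $\coker M$ is
distributed as $\fX\otimes R$, where $\fX$ has law $\nu_{a,b}$ with
\[
(a,b)=(\#I_1^+-\dim N^+,\ \#I_1^--\dim N^-)\equiv(\#I^+,\#I^-)\pmod2 .
\]
\end{lem}
\begin{proof}
Choose $I_2\subset I_1$ such that $N\to\BF^{I_2}$ is bijective. This map respects
signs, so $\#I_2^\pm=\dim N^\pm\equiv\#I_0^\pm\pmod 2$.

The matrix $Q=M_{I_0\cup I_2}$ is invertible for every value of $M_{I_1}$.
Indeed, let $(x_0,x_2)$ lie in the kernel of $\bar Q$. Pairing with $N$ gives
$x_2=0$. Then $x_0\in N$ has zero image in $\BF^{I_2}$, so $x_0=0$.

Hence $\coker M$ is the cokernel of the Schur complement
$M_{I_1\setminus I_2}+U^{\mathrm t}Q^{-1}U$, where $U$ is the off-diagonal block.
The second term lies in $\Alt(I_1\setminus I_2)$ and is independent of the
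first. So the sum is Haar random.
\end{proof}

\begin{cor}\label{cor:limit}
As $a,b\to\infty$ with $(a,b)\equiv\delta$, the measures $\nu_{a,b}$ converge in
total variation to a probability measure $\nu_\delta$.
\end{cor}
\begin{proof}
Apply Lemma \ref{lem:schur} in size $(a+2,b)$, with $I_0$ a single index of sign
$+$. Its hypothesis fails with probability $q^{-a-1}$. So $\nu_{a+2,b}$ and
$\nu_{a,b}$ differ by at most $q^{-a-1}$ on every event. The same argument
applies to $b$.
\end{proof}

When $\Gamma=\BZ_p$ has generator $\gamma$, put $t=\gamma-\gamma^{-1}$. Then
$\Omega=\BF[[t]]$, $\Omega^+=\BF[[t^2]]$ and $\Omega^-=t\Omega^+$.

\begin{lem}\label{lem:order}
Let $\Gamma=\BZ_p$, let $a+b$ be even, and let $M$ be the random matrix
$(\ref{eq:model})$. Let $\mu_a(r)$ be the probability that an alternating
$a\times a$ matrix over $\BF$ has corank $r$. Then for $|z|<\sqrt q$
\[
\mathbb E\big(z^{\ord_t\Pf M}\big)=\sum_{r}\mu_a(r)\,z^r
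\prod_{i=1}^{(r+b)/2}\frac{1-q^{1-2i}}{1-z^2q^{1-2i}} .
\]
\end{lem}
\begin{proof}
Condition on $\bar A$, of corank $r$. After a constant change of basis, $\bar A$
is the direct sum of an invertible block and zero. The Schur complement of the
corresponding block of $M$ has the form
\[
\begin{pmatrix}t^2A'&tB'\\-tB'^{\mathrm t}&C'\end{pmatrix},
\]
where $M'=\big(\begin{smallmatrix}A'&B'\\-B'^{\mathrm t}&C'\end{smallmatrix}\big)$
is a Haar random alternating matrix of size $r+b$ over $\BF[[t^2]]$. So $\Pf M$
is a unit times $t^r\Pf M'$.

In such a matrix of size $2i$, the first row is exactly divisible by $t^{2j}$
with probability $(1-q^{1-2i})q^{j(1-2i)}$. A change of basis depending only on
that row turns it into $(0,t^{2j},0,\dots,0)$. The Pfaffian is then a unit times
$t^{2j}$ times a Haar random Pfaffian of size $2i-2$. We conclude by induction.
\end{proof}

We return to arbitrary $d$. A surjection $\varphi:\Gamma\to\BZ_p$ induces
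$\varphi:\Omega\to\BF[[t]]$. Fix $\delta$, and let $e\in\{0,1\}$ be congruent to
$\delta^++\delta^-$. Let $U_m$ be the set of modules $\fX$ such that
\[
\varphi(\Fitt_e\fX)\not\subset(t^{p^m})\qquad\text{for every surjection }\varphi .
\]
These sets increase with $m$. Since $(t^{p^m})=(\gamma^{p^m}-1)$, membership in
$U_m$ depends only on $\fX\otimes R_m$.

\begin{prop}\label{prop:lines}
We have $\nu_\delta(U_m)\to1$ as $m\to\infty$.
\end{prop}
\begin{proof}
By Corollary \ref{cor:limit} it suffices to treat $\nu_{a,b}$ for fixed
$(a,b)\equiv\delta$. Let $P$ be the Pfaffian of a fixed principal submatrix of
size $a+b-e$. Then $P^2\in\Fitt_e(\coker M)$.

Each $\varphi$ maps $\Omega^\pm$ onto $\BF[[t]]^\pm$, so Lemma \ref{lem:order}
applies to $\varphi(P)$. Take $z=2<\sqrt q$. By Markov's inequality,
$\varphi(P)\in(t^{p^m})$ has probability $O(2^{-p^m})$, uniformly in $\varphi$.
This event depends only on $\varphi$ modulo $p^m$. Hence the complement of $U_m$
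has measure $O(p^{md}\,2^{-p^m})$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Fix a finite $m$ and put $R=R_m$. Implied constants may depend on $T$, $K_m$,
$\fn$ and $\fa_0$.

\subsection{A bilinear estimate}

The use of H\"older's inequality below is a standard device; compare
\cite[\S5]{FIMR} and \cite{Smi}.

\begin{prop}\label{prop:bilinear}
There is $\eta>0$ with the following property. Let $\tau,\tau'\in\CT$, let $\xi$
be a nontrivial character of the additive group $R^{s_\tau s_{\tau'}}$, and let
$y>\N\fa_0$ and $Z\geq2$. Then for all complex numbers
$|\alpha_\fl|,|\beta_{\fl'}|\leq1$
\[
\sum_{\N(\fl\fl')\leq Z}\alpha_\fl\,\beta_{\fl'}\,\xi(a(\fl,\fl'))
\ll Z(\log Z)^2\,y^{-\eta}.
\]
The sum is over admissible primes $\fl\neq\fl'$ of norm $>y$ with
$\tau(\fl)=\tau$ and $\tau(\fl')=\tau'$.
\end{prop}
\begin{proof}
Let $E$ be the fixed field of $\tau'$, and put
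$\chi_\fl=\xi\circ\psi_{\kappa_\fl,\tau'}$. This is a character of $G_E$ of
exponent $p$, unramified outside $\fl$ and a fixed finite set. We view it as a
ray class character modulo $\fq\fl\CO_E$, with $\fq$ fixed.

On an inertia group at $\fl$, the class $\kappa_\fl$ takes a nonzero value in
$\BF x'$. Apply Lemma \ref{lem:onto} to the subgroup generated by all inertia
groups above $\fl$. It shows that $\chi_\fl$ is ramified at some prime above
$\fl$. Hence $\chi_{\fl_1}\bar\chi_{\fl_2}$ is nontrivial for $\fl_1\neq\fl_2$.
Landau's extension of the P\'olya--Vinogradov inequality \cite{Lan} gives
constants $c_1,c_2>0$ with
\begin{equation}\label{eq:PV}
\sum_{\N\mathfrak m\leq Y}\chi_{\fl_1}\bar\chi_{\fl_2}(\mathfrak m)
\ll\N(\fl_1\fl_2)^{c_1}\,Y^{1-c_2},
\end{equation}
where $\mathfrak m$ runs over the ideals of $\CO_E$.

The decomposition group chosen at $\fl'$ determines a prime $\fL'$ of $E$ with
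$\N\fL'=\N\fl'$. By (\ref{eq:frob}) we have $\chi_\fl(\fL')=\xi(a(\fl,\fl'))$ for
$\fl'\neq\fl$, while $\chi_\fl(\fL')=0$ for $\fl'=\fl$.

We first bound the analogous sum $\Sigma$ over a box $\N\fl\leq Y_1$,
$\N\fl'\leq Y_2$. By antisymmetry we may assume $Y_1\leq Y_2$. Fix an integer $j$
with $jc_2\geq1+2c_1$. H\"older's inequality gives
\[
|\Sigma|^j\ll Y_1^{j-1}\sum_\fl\Big|\sum_{\fl'}\beta_{\fl'}\chi_\fl(\fL')\Big|^j
=Y_1^{j-1}\sum_{\N\mathfrak m\leq Y_2^j}\beta'_{\mathfrak m}
\sum_\fl\alpha'_\fl\,\chi_\fl(\mathfrak m),
\]
with $|\alpha'_\fl|\leq1$ and $|\beta'_{\mathfrak m}|\leq j!$. By the
Cauchy--Schwarz inequality and (\ref{eq:PV}), the last double sum is
\[
\ll Y_2^{j/2}\big(Y_1Y_2^j+Y_1^{2+2c_1}Y_2^{j(1-c_2)}\big)^{1/2}
\ll Y_1^{1/2}Y_2^j .
\]
Thus $\Sigma\ll Y_1Y_2\,y^{-3\eta}$ with $\eta=1/(6j)$.

Now put $h=y^{-\eta}$, and cut the range of each norm at the points $y(1+h)^i$.
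There are $O(h^{-2}\log^2Z)$ boxes lying inside the region $\N(\fl\fl')\leq Z$,
and each contributes $O(Zh^3)$. The remaining pairs satisfy
$Z(1+h)^{-2}<\N(\fl\fl')\leq Z$. For given $\fl$ there are $O(hZ/\N\fl)$ of them,
because $hZ/\N\fl\geq hy\geq1$. So they contribute $O(hZ\log Z)$.
\end{proof}

\subsection{Typical levels}

Let $\alpha^\pm>0$ be the Chebotarev densities of the admissible primes of sign
$\pm$, and put $\alpha=\alpha^++\alpha^-\leq1/2$. Write $\CA(X)$ for the set of
$\fa\in\CA$ of norm at most $X$, and $\omega^\pm(\fa)$ for the number of prime
factors of sign $\pm$. By Proposition \ref{prop:matrix} we have
$\delta^\pm(\fa)\equiv\delta^\pm(1)+\omega^\pm(\fa)$.

We use two standard estimates. The Selberg--Delange method for Frobenian sets
\cite[\S2]{Ser}, applied to the four functions
$(\pm1)^{\omega^+}(\pm1)^{\omega^-}$, gives
\begin{equation}\label{eq:count}
\#(\CA_\delta\cap\CA(X))\sim C_0X(\log X)^{\alpha-1},
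\end{equation}
with $C_0>0$ independent of $\delta$. Next, uniformly for weights
$0\leq\varrho(\fl)\leq2$, we have \cite[Theorem 01]{HT}
\begin{equation}\label{eq:upper}
\sum_{\fa\in\CA(X)}\prod_{\fl\mid\fa}\varrho(\fl)\ll\frac X{\log X}
\exp\Big(\sum_{\N\fl\leq X}\frac{\varrho(\fl)}{\N\fl}\Big).
\end{equation}

Put $\CL=\log\log X$ and $y=\exp(\CL^3)$. Write $\fa=\fb\fc$, where the primes of
$\fb$ have norm $\leq y$ and those of $\fc$ have norm $>y$. We call
$\fa\in\CA(X)$ \emph{typical} if the following hold.
\begin{enumerate}
\item[(i)] $\omega(\fb)\leq\sqrt\CL$, \ $\omega(\fc)\leq2\CL$, \ and
$\omega^\pm(\fc)\geq\alpha^\pm\CL/2$.
\item[(ii)] The map $S_\fb(0)\to\bigoplus_{\fl\mid\fc}H^1(F_\fl,\BT_0)$ is
injective.
\end{enumerate}

\begin{lem}\label{lem:typical}
The proportion of typical elements in $\CA(X)$ tends to $1$.
\end{lem}
\begin{proof}
Apply (\ref{eq:upper}) with $\varrho=2$ on the small primes, with $\varrho=2$ on
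the large primes, or with $\varrho=1/2$ on the large primes of sign $\pm$, and
with $\varrho=1$ elsewhere. The conditions in (i) then fail for proportions
\[
O(2^{-\sqrt\CL}\CL^3),\qquad O(4^{-\CL}\exp(\alpha\CL)),\qquad
O(2^{\alpha^\pm\CL/2}\exp(-\alpha^\pm\CL/2)\,\CL^3)
\]
respectively. All of these tend to $0$.

Fix $\fb$ with $\omega(\fb)\leq\sqrt\CL$, so that $\N\fb\leq\exp(\CL^{7/2})$. Let
$z\in S_\fb(0)$ be a nonzero eigenvector of $J$. We claim that
\begin{equation}\label{eq:many}
\sum_{y<\N\fl\leq X,\ \res_\fl z\neq0}\frac1{\N\fl}\geq c_3\CL
\end{equation}
for large $X$, where $\fl$ is admissible and $c_3>0$ does not depend on $\fb$ or
$z$.

To see this, work with $m=0$. As in Lemma \ref{lem:core}, there are $\tau$ and a
character $\xi$ of $\BF$ such that $\psi=\xi\circ\psi_{z,\tau}$ is nontrivial on
$G_L$. Let $\chi$ be a character of the cyclic group $\Gal(L/E)$, and let
$0<j<p$. The Hecke character $\chi\psi^j$ is not real, since it has order $p$ on
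$G_L$. Its conductor has norm at most $\exp(\CL^4)$. A non-real character has no
exceptional zero, so the prime ideal theorem \cite[\S5.10]{IK} gives
\[
\sum_{\exp(\CL^9)<\N\fL\leq X}\frac{\chi\psi^j(\fL)}{\N\fL}=O(1).
\]
By orthogonality, the primes $\fL$ in this range with Frobenius $\tau$ in $L/E$
and with $\psi(\fL)\neq1$ satisfy
$\sum1/\N\fL=(1-1/p)\CL/[L:E]+O(\log\CL)$. Those of degree $>1$ over $F$
contribute $O(1)$. Each of the others lies above an admissible $\fl$ with
$\res_\fl z\neq0$, and at most $[E:F]$ lie above the same $\fl$. This proves
(\ref{eq:many}).

By (\ref{eq:upper}) and (\ref{eq:many}), the number of $\fc$ of norm
$\leq X/\N\fb$ with $\res_\fl z=0$ for all $\fl\mid\fc$ is
$O(X(\log X)^{\alpha-1-c_3}/\N\fb)$. There are at most $q^{\sqrt\CL+O(1)}$ classes
$z$, and $\sum_\fb1/\N\fb\ll\CL^3$. The kernel in (ii) is stable under $J$. So
(ii) fails for a proportion $o(1)$.
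\end{proof}

\subsection{Conclusion of the proof}

The density of $\CA_\delta$ is given by (\ref{eq:count}). We now count typical
$\fa=\fb\,\fl_1\cdots\fl_r$, taking every ordering of the large primes with
weight $1/r!$. Let $X$ be so large that $y>\N\fa_0$. Then
$I(\fa)=I(\fb)\sqcup\{\fl_1,\dots,\fl_r\}$.

Define the \emph{shape} $\sigma$ of $(\fb;\fl_1,\dots,\fl_r)$ to consist of
$\fb$, $r$, the elements $\tau(\fl_i)$, and the symbols $a(\fl,\fl_i)$ for
$\fl\in I(\fb)$. It determines $\delta(\fa)$, and it determines all entries of
$M_{I(\fa)}$ outside the block
\[
B=(a(\fl_i,\fl_j))\in\Alt_\sigma:=\Alt(\{1,\dots,r\}).
\]
By Proposition \ref{prop:matrix} for $m=0$, condition (ii) is the hypothesis of
Lemma \ref{lem:schur} with $I_0=I(\fb)$. In particular the shape decides whether
$\fa$ is typical.

Fix a typical shape $\sigma$. Let $n_\sigma$ be the number of tuples of this
shape with $\N\fa\leq X$, and let $n_\sigma(B)$ be the number of those with block
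$B$. A nontrivial character of $\Alt_\sigma$ has the form
$\prod_{i<j}\xi_{ij}(a_{ij})$ with some $\xi_{ij}\neq1$. To sum it over the
tuples, first fix all primes other than $\fl_i$ and $\fl_j$. Each remaining
factor of the character, and each condition imposed by the shape, involves at
most one of $\fl_i$ and $\fl_j$. The same is true of the condition that they
differ from the fixed primes. So Proposition \ref{prop:bilinear} applies.
Summing over the other primes and using Fourier inversion, we get
\[
\Big|n_\sigma(B)-\frac{n_\sigma}{\#\Alt_\sigma}\Big|
\ll\frac X{\N\fb}(\log X)^2\Big(\sum_{\N\fl\leq X}\frac1{\N\fl}\Big)^{r-2}y^{-\eta}
\ll\frac X{\N\fb}\exp(-\eta\CL^3/2).
\]
For given $\fb$ there are $\exp(O(\CL^2))$ pairs $(\sigma,B)$. Hence the sum of
all these errors is $o(X/\log X)$, which is negligible by (\ref{eq:count}).

We may therefore treat $B$ as uniformly distributed within each typical shape.
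By Proposition \ref{prop:matrix} and Lemma \ref{lem:schur}, the proportion of $B$
giving $\fX_\fa\otimes R\cong Y$ is $\nu_{a,b}\{\fX\otimes R\cong Y\}$. Here
$(a,b)\equiv\delta(\fa)$, and by (i)
\[
\min(a,b)\geq\min(\alpha^+,\alpha^-)\CL/2-\sqrt\CL-\omega(\fa_0).
\]
By Corollary \ref{cor:limit} this proportion is
$\nu_{\delta(\fa)}\{\fX\otimes R\cong Y\}+o(1)$, uniformly in $\sigma$. Together
with Lemma \ref{lem:typical} this proves Theorem \ref{thm:main}. \qed

\section{Mordell--Weil groups and theta elements}

\noindent{\it Proof of Corollary \ref{cor-a}.} By Theorem \ref{thm:main} and
Proposition \ref{prop:lines}, the $\fa\neq1$ such that $\fX_\fa\in U_m$ for some
$m$ form a set of density one. Fix such $\fa$ and $m$, and put $e=e(\fa)$.

A character $\chi$ of $\Gamma$ of order $p^n$ factors through a surjection
$\varphi:\Gamma\to\BZ_p$. By Lemma \ref{lem:control}(2) there is
$h\in\Fitt_e\fX(g)$ such that $\varphi(h)$ is nonzero modulo $(\varpi,t^{p^m})$.
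By the Weierstrass preparation theorem, $\varphi(h)$ vanishes at fewer than
$p^m$ characters of $\BZ_p$. Its zeros are stable under conjugation over $E_g$.
So $\chi(h)\neq0$ as soon as $[E_g(\mu_{p^n}):E_g]\geq p^m$, a condition that
excludes only finitely many $\chi$. For the other $\chi$, the specialization of
$\fX(g)$ at $\chi$ has rank at most $e$. Now (1) follows from Lemma
\ref{lem:control}(3).

Suppose that $k=2$ and $e=0$. Since $g$ is special at the primes dividing $\fa$,
the variety $\mathbf A_g$ exists as a quotient of the Jacobian of a Shimura
curve. By (1) and Kummer theory, the rank of $\mathbf A_g(K_n)$ is constant for
$n\geq n_0$. The torsion subgroup of $\mathbf A_g(K_\infty)$ is finite, as one
sees by reducing at two inert primes of good reduction with different residue
characteristics. Let $N_0$ be its order. If $x\in\mathbf A_g(K_\infty)$ and
$\gamma$ fixes $K_{n_0}$, then $\gamma x-x$ is torsion. Hence
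$N_0\,\mathbf A_g(K_\infty)\subset\mathbf A_g(K_{n_0})$, which proves (2). \qed

\vskip 10pt
\noindent{\it Proof of Corollary \ref{cor-b}.} The condition $\dim\fX=2j$ depends
only on $\fX\otimes R_m$ once $p^m>2j$. Also $\dim\coker M=2\ord_t\Pf M$. So by
Theorem \ref{thm:main} we must let $a,b\to\infty$ in Lemma \ref{lem:order}, and
average over $\delta=(0,0)$ and $\delta=(1,1)$.

Counting alternating matrices according to their kernel gives, for
$r\equiv a\pmod2$,
\[
\mu_a(r)=\binom ar_{\!q}\,q^{-r(a-r)-r(r-1)/2}\prod_{i=1}^{(a-r)/2}(1-q^{1-2i})
\ \longrightarrow\
\frac{q^{-r(r-1)/2}}{\prod_{j=1}^r(1-q^{-j})}\prod_{i\geq1}(1-q^{1-2i}).
\]
The stated formula follows from Euler's identity
\[
\sum_{r\geq0}\frac{q^{-r(r-1)/2}\,z^r}{\prod_{j=1}^r(1-q^{-j})}
=\prod_{i\geq0}(1+zq^{-i}),
\]
which also shows that every $\pi_j$ is positive. \qed

\vskip 10pt
\noindent{\it Proof of Theorem \ref{thm:analytic}.} Enlarge $E_g$ to contain
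$E_f$, and extend scalars to $\BF_g$. For $\omega(\fc)$ even, a \emph{form of
level $\fc$} will mean a $(1,1)$-admissible form $(\fn^-\fc,h)$ in the sense of
\cite[Definition 1.4]{Xie}. This is a nonzero mod $\varpi$ eigenform, congruent
to $f$, on the definite quaternion algebra of discriminant $\fn^-\fc$. It has a
theta element $\theta(h)\in\Omega$. We write $\sim$ for equality up to a unit of
$\Omega$. We need the following results of \cite{Wang,Xie}.
\begin{enumerate}
\item[(a)] There is a form of level $1$ whose theta element is the reduction of
$\theta(f)$, and this reduction is nonzero \cite[Propositions 1.6, 1.7]{Xie}.
\item[(b)] If $h$ has level $\fc$ and $\fl\nmid\fc$ is admissible, there is a
Heegner class $\kappa_h(\fl)\in S_{\fc\fl}(\infty)$ with
$\res_\fl\kappa_h(\fl)\sim\theta(h)w_\fl$ \cite[Propositions 3.5, 3.6]{Xie}.
\item[(c)] If moreover $\fl'\nmid\fc\fl$ is admissible and
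$\res_{\fl'}\kappa_h(\fl)\neq0$, there is a form $h'$ of level $\fc\fl\fl'$ with
$\res_{\fl'}\kappa_h(\fl)\sim\theta(h')u_{\fl'}$ \cite[Proposition 3.15]{Xie}.
\item[(d)] Two forms with the same level and the same Hecke eigenvalues are
proportional \cite[Proposition 1.5]{Xie}.
\end{enumerate}

We claim that if $e(\fa)=0$ and $P(\fa)\neq0$, then there is a form of level
$\fa$ with theta element $\sim P(\fa)$. This is a version of the rigidity theorem
of \cite{How}. For $\fa=1$ it follows from (a) and $(\mathrm{MC})$, because
$\Omega$ is factorial. In particular $P(1)\neq0$, so $S_1(\infty)=0$.

For $\fa\neq1$, choose $\fl'\mid\fa$ and put $\fb=\fa/\fl'$. By Lemma
\ref{lem:pfvector} we have $Z_\fb\neq0$. Since $S_1(\infty)=0$, there is
$\fl\mid\fb$ with $\res_\fl Z_\fb\neq0$, that is, with $P(\fb/\fl)\neq0$. By
induction there is $h$ of level $\fb/\fl$ with $\theta(h)\sim P(\fb/\fl)$. By (b),
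$\res_\fl\kappa_h(\fl)\sim\res_\fl Z_\fb$. As $S_\fb(\infty)$ is torsion-free of
rank one, we get $\kappa_h(\fl)\sim Z_\fb$. Hence
$\res_{\fl'}\kappa_h(\fl)\sim P(\fa)u_{\fl'}\neq0$, and (c) proves the claim.

The newform $g$ again satisfies the assumptions of \cite{Xie}. By
\cite[Theorem 0.2, Corollary 0.4]{Xie}, the module $\fX(g)/\varpi$ is torsion, so
$P(\fa)\neq0$. Applying (a) to $g$ gives a form of level $\fa$ whose theta element
is the reduction of $\theta(g)$. Its Hecke eigenvalues agree with those of the
form in the claim, since all of them can be read from $T$. By (d), $\theta(g)$
reduces to a unit times $P(\fa)$. This proves the first assertion, and (2)
follows.

For (1), suppose that $\fX_\fa\in U_m$. The Weierstrass argument in the proof of
Corollary \ref{cor-a} applies to $L_p(K_\infty,g)$. It shows that
$\chi(L_p(K_\infty,g))\neq0$ for all but finitely many $\chi$. By the
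interpolation formula \cite{Hun}, this number is a multiple of
$L(g/K,\chi,k/2)$. \qed

\section{Examples}\label{sec:example}

Let $f$ correspond to an elliptic curve $\mathcal E/F$ without complex
multiplication, whose conductor factors as in the introduction. Let $p$ be large,
and suppose that $a_v^2\not\equiv0,1\pmod p$ for all $v\mid p$. By Serre's open
image theorem, $G_F$ maps onto $\mathrm{GL}_2(\BF_p)\times\Gal(K/F)$, which gives
(H1). The other parts of (H) hold for large $p$ as well. Suppose also that the
level is definite and $L(\mathcal E/K,1)\neq0$. Then the interpolation formula
shows that $\theta(f)$ is a unit for all but finitely many such $p$. So Theorem
\ref{thm:analytic} applies unconditionally.

Next we show that exceptional levels exist. Let $\mathcal E_0/\BQ$ be an elliptic
curve without complex multiplication, of conductor $N$. Let $K_0$ be an imaginary
quadratic field in which the primes dividing $N$ split. Let $F$ be real
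quadratic, put $K=FK_0$, and take $p$ as above and inert in $F$. The base change
of $\mathcal E_0$ to $F$ has $\fn^-=1$, so it is definite, and $d=2$. The field
$K_\infty$ contains the anticyclotomic $\BZ_p$-extension of $K_0$. Over that
extension $\mathcal E_0$ has infinite rank, by the theorem of Cornut and Vatsal
\cite{Cor,Vat}. So the conclusion of Corollary \ref{cor-a} fails at $\fa=1$. In
particular the condition $F_\fp=\BQ_p$ cannot simply be dropped from
\cite[Corollary 0.3]{Xie}.

\begin{rem}
The proof of Theorem \ref{thm:main} uses neither CM points nor modularity. It
applies without change to a symplectic $T$ of any dimension with multiplier
$\epsilon$, provided that the following hold. The conclusions of Lemma
\ref{lem:image} are true. The subspaces $F_v^+T$ for $v\mid p\fn^-$ are
Lagrangian, with the vanishing of $H^0$ required in (H2). There are admissible
primes of both signs, where now $s_\fl$ must be a simple eigenvalue of Frobenius
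and $-s_\fl$ must not be an eigenvalue.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BD05} M. Bertolini, H. Darmon: {\it Iwasawa's main conjecture for
elliptic curves over anticyclotomic $\BZ_p$-extensions.} Ann. Math. 162 (2005),
1--64.

\bibitem{BKLPR} M. Bhargava, D. Kane, H. Lenstra, B. Poonen, E. Rains: {\it
Modeling the distribution of ranks, Selmer groups, and Shafarevich--Tate groups
of elliptic curves.} Camb. J. Math. 3 (2015), 275--321.

\bibitem{CKL} F. Castella, C.-H. Kim, M. Longo: {\it Variation of anticyclotomic
Iwasawa invariants in Hida families.} Algebra Number Theory 11 (2017),
2339--2368.

\bibitem{Cor} C. Cornut: {\it Mazur's conjecture on higher Heegner points.}
Invent. Math. 148 (2002), 495--523.

\bibitem{CV} C. Cornut, V. Vatsal: {\it Nontriviality of Rankin--Selberg
$L$-functions and CM points.} London Math. Soc. Lecture Note Ser. 320 (2007),
121--186.

\bibitem{DT} F. Diamond, R. Taylor: {\it Nonoptimal levels of mod $l$ modular
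representations.} Invent. Math. 115 (1994), 435--462.

\bibitem{EJV} J. Ellenberg, S. Jain, A. Venkatesh: {\it Modeling
$\lambda$-invariants by $p$-adic random matrices.} Comm. Pure Appl. Math. 64
(2011), 1243--1262.

\bibitem{FK} \'E. Fouvry, J. Kl\"uners: {\it On the $4$-rank of class groups of
quadratic number fields.} Invent. Math. 167 (2007), 455--513.

\bibitem{FIMR} J. Friedlander, H. Iwaniec, B. Mazur, K. Rubin: {\it The spin of
prime ideals.} Invent. Math. 193 (2013), 697--749.

\bibitem{Gee} T. Gee: {\it Automorphic lifts of prescribed types.} Math. Ann. 350
(2011), 107--144.

\bibitem{HT} R. Hall, G. Tenenbaum: {\it Divisors.} Cambridge Tracts in Math. 90,
1988.

\bibitem{HKR} J. Hatley, D. Kundu, A. Ray: {\it Statistics for anticyclotomic
Iwasawa invariants of elliptic curves.} arXiv:2106.01517.

\bibitem{HB} D. R. Heath-Brown: {\it The size of Selmer groups for the congruent
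number problem, II.} Invent. Math. 118 (1994), 331--370.

\bibitem{How} B. Howard: {\it Bipartite Euler systems.} J. Reine Angew. Math. 597
(2006), 1--25.

\bibitem{Hun} P.-C. Hung: {\it On the non-vanishing mod $\ell$ of central
$L$-values with anticyclotomic twists for Hilbert modular forms.} J. Number
Theory 173 (2017), 170--209.

\bibitem{IK} H. Iwaniec, E. Kowalski: {\it Analytic number theory.} Amer. Math.
Soc. Colloq. Publ. 53, 2004.

\bibitem{KMR} Z. Klagsbrun, B. Mazur, K. Rubin: {\it A Markov model for Selmer
ranks in families of twists.} Compos. Math. 150 (2014), 1077--1106.

\bibitem{Lan} E. Landau: {\it Verallgemeinerung eines P\'olyaschen Satzes auf
algebraische Zahlk\"orper.} G\"ott. Nachr. (1918), 478--488.

\bibitem{Longo} M. Longo: {\it Anticyclotomic Iwasawa's main conjecture for
Hilbert modular forms.} Comment. Math. Helv. 87 (2012), 303--353.

\bibitem{MR04} B. Mazur, K. Rubin: {\it Kolyvagin systems.} Mem. Amer. Math. Soc.
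168 (2004), no. 799.

\bibitem{MR05} B. Mazur, K. Rubin: {\it Organizing the arithmetic of elliptic
curves.} Adv. Math. 198 (2005), 504--546.

\bibitem{PW} R. Pollack, T. Weston: {\it On anticyclotomic $\mu$-invariants of
modular forms.} Compos. Math. 147 (2011), 1353--1381.

\bibitem{PR} B. Poonen, E. Rains: {\it Random maximal isotropic subspaces and
Selmer groups.} J. Amer. Math. Soc. 25 (2012), 245--269.

\bibitem{Ser} J.-P. Serre: {\it Divisibilit\'e de certaines fonctions
arithm\'etiques.} Enseign. Math. 22 (1976), 227--260.

\bibitem{Smi} A. Smith: {\it The distribution of $\ell^\infty$-Selmer groups in
degree $\ell$ twist families I, II.} arXiv:2207.05674, arXiv:2207.05143.

\bibitem{Vat} V. Vatsal: {\it Special values of anticyclotomic $L$-functions.}
Duke Math. J. 116 (2003), 219--261.

\bibitem{Wang} H. Wang: {\it On the anticyclotomic Iwasawa main conjecture for
Hilbert modular forms of parallel weights.} arXiv:1909.12374.

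\bibitem{Xie} B. Xie: {\it Iwasawa theory of Hilbert modular forms for
anticyclotomic extensions.} arXiv:1909.10162.

\bibitem{Zha} W. Zhang: {\it Selmer groups and the indivisibility of Heegner
points.} Camb. J. Math. 2 (2014), 191--253.

\end{thebibliography}
\end{document}
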